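\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\db}{\bar{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1: }}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exap}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Convergence and sharp asymptotics of Bergman kernels under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a sequence of complete polarized K\"ahler manifolds with Ricci curvature bounded below. We prove that the volume-normalized Bergman kernels subconverge with no non-collapsing assumption. The limit is a spectral projection on the limit of the circle bundles.

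On a non-collapsed limit, we show that the polarization has index $q(x)\leq 1/\Theta(x)$ at a point of volume density $\Theta(x)$, and that $m^{-n}\rho_m(x)\to1/\Theta(x)$ along the multiples of $q(x)$. We prove the upper bound in a conjecture of Donaldson--Sun with its sharp constant, and a positive lower bound for the powers that they predicted. Finally, we prove the uniform estimate $\|m^{-n}\rho_m-1\|_{L^p}\leq Cm^{-1/p}$ on non-collapsed balls. This rate is optimal for every $1\leq p<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a polarized K\"ahler manifold $(M,\omega,\LL,h)$ we mean a connected complete K\"ahler manifold of complex dimension $n$, together with a Hermitian holomorphic line bundle such that $\Ric(h)=2\pi\omega$. With $dV=\omega^n/n!$, its Bergman kernels are
$$\rho_m(x)=\sup\Big\{|s(x)|^2:\ s\in H^0(M,\LL^m),\ \int_M|s|^2dV\leq1\Big\}.$$

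On a fixed compact manifold, $m^{-n}\rho_m\to1$ by Tian \cite{T1}, and there is a full expansion by Catlin \cite{Cat} and Zelditch \cite{Ze}. Uniform lower bounds in families are known as partial $C^0$-estimates. They go back to Tian \cite{T2}. For non-collapsed manifolds they were proved by Donaldson--Sun \cite{DS} under a two-sided Ricci bound, and by Liu--Sz\'ekelyhidi \cite{LS} under a lower bound. Dai--Liu \cite{DL} have recently constructed the complex structure of non-collapsed limits without a polarization.

Let $(M_l,\omega_l,\LL_l,h_l,p_l)$ be pointed polarized K\"ahler manifolds with $\Ric(\omega_l)\geq-\Lambda\omega_l$, where $\Lambda\geq0$. Put $v_l=\Vol(B_1(p_l))$. Our starting point is a theorem of Zhou \cite[Theorem 1.1]{Z}, which assumes $v_l\geq v>0$. It says that, along a subsequence, the $\LL_l$ converge to a line bundle $\LL_\infty$ on the regular part of the limit $X$, that some power of $\LL_\infty$ extends across any given point, and that $\rho_{l,m}$ converges to the Bergman kernel of $\LL^m_\infty$ for $m>\Lambda/2\pi$. We remove the volume assumption from the convergence, identify the power, and find the asymptotics of the limit kernels.

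A collapsed limit need not be a complex space, so we work with circle bundles. Let $P_l\subset\LL_l^{-1}$ be the unit circle bundle, with the connection metric whose fibres have length $2\pi$ and the measure $\nu_l=dV_{P_l}/(2\pi v_l)$. A section $s$ of $\LL_l^m$ is a function $\hat s$ on $P_l$ of \emph{weight} $m$, meaning that $\hat s(e^{i\theta}y)=e^{im\theta}\hat s(y)$. The full Bergman kernel is $K_{l,m}(y,y')=\sum_j\hat s_j(y)\overline{\hat s_j(y')}$, where $\{s_j\}$ is an orthonormal basis of the $L^2$ holomorphic sections.

\begin{thm}\label{thmA}
After passing to a subsequence, $(P_l,\nu_l)$ converges in the $S^1$-equivariant pointed measured Gromov--Hausdorff sense to a space $(Y,\nu)$, and $M_l$ converges to $X=Y/S^1$. Let $K_{Y,m}$ be the reproducing kernel of
$$\big\{f\in L^2(Y,\nu):\ f\text{ has weight }m,\ -\Delta_Yf=(m^2+2\pi nm)f\big\}.$$
Then $v_lK_{l,m}\to K_{Y,m}$ locally uniformly for every $m>\Lambda/2\pi$. In particular $v_l\rho_{l,m}$ converges locally uniformly to a function on $X$. No lower bound on $v_l$ is assumed.
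\end{thm}

The range of $m$ is sharp \cite[Example 4.5]{Z}. The use of circle bundles and of a spectral gap is due to Hattori \cite{H1,H2} and Hattori--Yamashita \cite{HY}. They obtained spectral convergence for bundles over compact manifolds and for degenerations along Lagrangian fibrations.

The space $Y$ also gives new information in the non-collapsed case. Let $\V_N$ be the volume of the unit ball in $\mathbb R^N$. For $x\in X$, let $\Gamma_x\subset S^1$ be the stabilizer of a point of $Y$ over $x$, and let $\Theta(x)=\lim_{r\to0}\mathcal H^{2n}(B_r(x))/(\V_{2n}r^{2n})$.

\begin{thm}\label{thmB}
In Theorem \ref{thmA}, assume that $v_l\geq v>0$, and put $\rho_{X,m}=\lim_l\rho_{l,m}$ for $m>\Lambda/2\pi$. Let $x_l\to x\in X$, and let $q(x)$ be the order of $\Gamma_x$.
\begin{enumerate}
\item We have $q(x)\leq1/\Theta(x)$.
\item If $q(x)\nmid m$, then $\rho_{X,m}(x)=0$. Along the multiples of $q(x)$,
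$$\lim_{m\to\infty}m^{-n}\rho_{X,m}(x)=\frac1{\Theta(x)}.$$
\item There are $r,C>0$ and, for all large $l$, holomorphic sections $e_l$ of $\LL_l^D$ on $B_r(x_l)$ with $C^{-1}\leq|e_l|\leq C$, if and only if $q(x)\mid D$.
\end{enumerate}
\end{thm}

The extension of $\LL_\infty^D$ in \cite{Z} is built from frames as in (3), so one may take $D=q(x)$ there. For orbifolds, (2) is contained in the work of Dai--Liu--Ma \cite{DLM}.

We next turn to a conjecture of Donaldson--Sun. For $c\in(0,1]$, let $D(c)$ be the least common multiple of the positive integers not exceeding $1/c$. Consider compact polarized manifolds with $|\Ric|\leq1$, bounded diameter, and volume ratios at least $c$. Conjecture 5.15 of \cite{DS} predicts that, for $D=D(c)$ and any $\eta<1$,
$$\eta\leq(mD)^{-n}\rho_{mD}\leq\frac1{c\eta}$$
for all $m$ beyond a uniform threshold. K.~Zhang \cite{KZ} proved two-sided bounds with unspecified constants and an unspecified $D$. Zhou \cite[Theorem 1.7]{Z} showed that the lower bound cannot hold with $\eta$ close to $1$. We prove the rest of the conjecture, under weaker hypotheses.

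\begin{thm}\label{thmC}
Given $n$ and $c\in(0,1]$, there is $b=b(n,c)>0$ with the following property. Let $(M,\omega,\LL,h)$ be polarized with $\Ric(\omega)\geq-\Lambda\omega$. Let $x\in M$ satisfy $\Vol(B_r(x))\geq c\V_{2n}r^{2n}$ for all $r\leq r_0$. Then for $\eta\in(0,1)$, $D=D(c)$ and all $m\geq m_0(n,\Lambda,c,r_0,\eta)$,
$$m^{-n}\rho_m(x)\leq\frac1{c\eta}\qquad\text{and}\qquad(mD)^{-n}\rho_{mD}(x)\geq b.$$
If $\Ric(\omega)\geq0$ and the volume bound holds for all $r>0$, then $\rho_m\leq m^n/c$ for every $m\geq1$.
\end{thm}

\begin{rmk}
The constant $1/c$ is optimal (Example \ref{exsharp}). We do not determine the best $b$, and we do not claim that $D(c)$ is the least admissible integer. The proof does not use earlier partial $C^0$-estimates or holomorphic charts. Peak sections are obtained from an eigenvalue problem on the smooth manifolds.
\end{rmk}

Our last result concerns the $L^p$ expansion. Zhou \cite[Proposition 1.4]{Z} proved that $m^{-n}\rho_m\to1$ in $L^p$ uniformly on non-collapsed balls, without a rate. A rate is indicated there only under a two-sided Ricci bound.

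\begin{thm}\label{thmD}
Let $(M,\omega,\LL,h)$ be polarized with $\Ric(\omega)\geq-\Lambda\omega$ and $\Vol(B_1(x_0))\geq v>0$. There is $C=C(n,\Lambda,v)$ such that
$$\big\|m^{-n}\rho_m-1\big\|_{L^p(B_1(x_0))}\leq Cm^{-1/p}\qquad\text{for all }m\geq1,\ 1\leq p<\infty.$$
The exponent $1/p$ cannot be improved for any $n$ and $p$.
\end{thm}

Thus the error in $L^1$ has the order of the second Tian--Yau--Zelditch term, although there is no uniform second-order expansion in $L^1$ \cite[Example 6.1]{Z}.

Section \ref{secprelim} contains background material, and Theorem \ref{thmA} is proved in Section \ref{secconv}. In Section \ref{secpol} we bound the index and construct peak sections. Theorems \ref{thmC} and \ref{thmB} are proved in Section \ref{secC0}, and Theorem \ref{thmD} in Section \ref{secLp}.

\section{Preliminaries}\label{secprelim}

We write $g$ for the Riemannian metric, $\Delta$ for its Laplacian and $S$ for its scalar curvature. The symbol $\Psi(\epsilon|a)$ denotes a quantity that tends to $0$ with $\epsilon$ when $a$ is fixed. The Euclidean ball of radius $r$ about $0\in\CC^n$ is $\BB_r$. A K\"ahler potential is a function $\phi$ with $\omega=\frac i2\partial\db\phi$. The first Bergman kernel of $(M,m\omega,\LL^m,h^m)$ is $m^{-n}\rho_m$.

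\subsection{Holomorphic sections}
On sections of $\LL^m$ we have $\nabla^*\nabla=2\db^*\db+2\pi nm$. A holomorphic section satisfies $\Delta\log|s|^2=-4\pi nm$ away from its zeros.

Assume $\Ric(\omega)\geq-\Lambda\omega$, and let $\Pi$ be the orthogonal projection onto the $L^2$ holomorphic sections of $\LL^m$. H\"ormander's estimate \cite{Dem} gives
\begin{equation}\label{horm}
\|s-\Pi s\|_{L^2}^2\leq(2\pi m-\Lambda)^{-1}\|\db s\|_{L^2}^2\qquad\text{if }2\pi m>\Lambda.
\end{equation}
By Moser iteration \cite[Lemma 4.2]{Z}, a holomorphic section of $\LL$ on $B_1(x)$ satisfies
\begin{equation}\label{mv}
|s(x)|^2+|\nabla s(x)|^2\leq\frac{C(n,\Lambda)}{\Vol(B_1(x))}\int_{B_1(x)}|s|^2dV.
\end{equation}

\subsection{Circle bundles}
Let $P\subset\LL^{-1}$ be the unit circle bundle, $\alpha$ its real connection form, and $g_P=g+\alpha^2$. Then $P$ is complete. Since $d\alpha=\pm2\pi\omega$ is parallel, O'Neill's formulas show that $\Ric(g_P)$ has no mixed terms. It equals $\Ric(g)-2\pi^2g$ on horizontal vectors and $2n\pi^2$ on the unit vertical vector. Hence
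\begin{equation}\label{ricP}
\Ric(g_P)\geq-(\Lambda+2\pi^2)g_P.
\end{equation}
On functions of weight $m$,
\begin{equation}\label{lapP}
-\Delta_P=2\db^*\db+\lambda_m,\qquad\lambda_m=m^2+2\pi nm.
\end{equation}

We use the following form of heat kernel convergence.

\begin{thm}[{\cite[Theorem 3.3]{AHT}}]\label{heat}
Suppose that complete manifolds of fixed dimension, with a uniform lower Ricci bound and normalized volume measures, converge in the pointed measured Gromov--Hausdorff sense. Then their heat kernels satisfy $H^l_t(y_l,y_l')\to H_t(y,y')$ whenever $y_l\to y$, $y_l'\to y'$ and $t>0$.
\end{thm}

\subsection{Almost conical and almost Euclidean balls}
The next statement is part of the almost volume cone theorem of Cheeger--Colding \cite{CC1}; see also \cite[Section 9]{Ch}. The gradient bound is the Cheng--Yau estimate.

\begin{thm}\label{cone}
Let $(M_l,g_l,x_l)$ be complete of real dimension $2n$, with $\Ric\geq-\epsilon_l\to0$. Suppose that $\Vol(B_r(x_l))\to\Theta\V_{2n}r^{2n}$ for every $r>0$, where $\Theta>0$. Put $r_l=d(x_l,\cdot)$. For each $R\geq2$ and large $l$, there are smooth functions $f_l$ on $B_{2R}(x_l)$ with $\Delta f_l=2n$ and
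$$\sup_{B_{2R}(x_l)}\big|f_l-\tfrac12r_l^2\big|+\int_{B_{2R}(x_l)}\Big(|\nabla^2f_l-g_l|^2+\big||\nabla f_l|^2-r_l^2\big|\Big)dV\to0.$$
Moreover $|\nabla f_l|\leq C(n)(1+r_l)$ on $B_R(x_l)$.
\end{thm}

The rest of this subsection is needed only for Theorem \ref{thmD}. On a K\"ahler manifold with $\Ric\geq-\Lambda$, $\Lambda>0$, define the scale-invariant quantity
$$\delta(x,r)=r^{2-2n}\int_{B_r(x)}(S+2n\Lambda)\,dV+\Lambda r^2.$$
Call $B_r(x)$ \emph{$\epsilon$-regular} if $\delta(x,r)\leq\epsilon$, and $B_r(x)$ carries a holomorphic chart $z$ with $z(x)=0$ and a K\"ahler potential $\phi_0$ such that
$$\big||z|-d(x,\cdot)\big|\leq\epsilon r,\qquad\big|\phi_0-|z|^2\big|\leq\epsilon r^2.$$

\begin{prop}\label{reg}
Assume the hypotheses of Theorem \ref{thmD}, and let $\epsilon>0$. There is a measurable function $x\mapsto r_x\in(0,1]$ on $B_1(x_0)$ such that $B_r(x)$ is $\epsilon$-regular for all $r\leq r_x$, and
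$$\Vol\{x:r_x<r\}+\int_{B_1(x_0)}\delta(x,r)\,dV(x)\leq C(n,\Lambda,v,\epsilon)\,r^2\qquad\text{for }0<r\leq1.$$
\end{prop}

\begin{proof}
Fix $\epsilon'>0$. By \cite[Theorem 1.7]{CJN}, the points of $B_1(x_0)$ at which no ball of radius in $[r,1)$ is $(2n-1,\epsilon')$-symmetric have volume at most $Cr^2$. Non-collapsed limits have no boundary \cite[Theorem 6.2]{CC2}. So at any other point $x$, volume convergence and Bishop--Gromov show that all balls $B_t(x)$ with $t\leq\kappa r$ are $\Psi(\epsilon'|n,\Lambda,v)t$-close to Euclidean balls. Here $\kappa=\kappa(n,\Lambda,v,\epsilon')>0$.

Liu--Sz\'ekelyhidi \cite[Theorem 1.4 and the corollary following it]{LS} prove that a ball is $\epsilon$-regular if a much larger concentric ball is almost Euclidean and has almost nonnegative Ricci curvature. This gives $r_x$.

Finally, $\int_{B_2(x_0)}|S|\,dV\leq C(n,\Lambda,v)$. This is due to \cite{LS} for polarized manifolds, and to Jiang--Liu \cite[Theorem 1.1]{JL} for all complete K\"ahler manifolds. Fubini's theorem and Bishop's inequality now bound the integral of $\delta$.
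\end{proof}

\section{Convergence of Bergman kernels}\label{secconv}

\pf{Theorem \ref{thmA}}
The preimage of $B_1(p_l)$ in $P_l$ has $\nu_l$-measure $1$. It lies between the balls of radii $1$ and $1+\pi$ about a point over $p_l$. By \eqref{ricP} and Gromov's compactness theorem, a subsequence of $(P_l,\nu_l)$ converges to some $(Y,\nu)$. The action maps $S^1\times P_l\to P_l$ are uniformly Lipschitz. So along a further subsequence they converge to an action by measure-preserving isometries, and $M_l=P_l/S^1\to Y/S^1$.

On each $P_l$ and on $Y$, let $A$ be the restriction of $-\Delta-\lambda_m$ to the $L^2$ functions of weight $m$. The kernel of $e^{-tA}$ is
$$Q_t(y,y')=\frac{e^{\lambda_mt}}{2\pi}\int_0^{2\pi}e^{-im\theta}H_t(e^{i\theta}y,y')\,d\theta.$$
By Theorem \ref{heat}, $Q^l_t\to Q^Y_t$ locally uniformly for each $t>0$. Put $k_y=Q_1(\cdot,y)$, and let $\Pi_0$ be the projection onto $\ker A$. For $t\geq2$,
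\begin{equation}\label{spec}
Q_t(y,y')=\langle e^{-(t-2)A}k_{y'},k_y\rangle,
\end{equation}
and the reproducing kernel of $\ker A$ is $\langle\Pi_0k_{y'},k_y\rangle$.

On $P_l$, this reproducing kernel is $v_lK_{l,m}$, by \eqref{lapP}. By \eqref{horm}, the spectrum of $A$ lies in $\{0\}\cup[\gamma,\infty)$, where $\gamma=2(2\pi m-\Lambda)>0$. Therefore
\begin{equation}\label{gap}
\big|Q_t^l(y,y')-v_lK_{l,m}(y,y')\big|\leq e^{-\gamma(t-2)}\sqrt{Q_2^l(y,y)\,Q_2^l(y',y')}.
\end{equation}
Also $Q^l_t(y,y)\leq Q^l_2(y,y)$ for $t\geq2$.

The last inequality passes to $Y$. By \eqref{spec}, the spectral measure of each $k_y$ on $Y$ is then supported in $[0,\infty)$. Hence $Q_t^Y\to K_{Y,m}$ pointwise as $t\to\infty$. Now let $y_l\to y$ and $y_l'\to y'$. Letting $l\to\infty$ and then $t\to\infty$ in \eqref{gap} gives $v_lK_{l,m}(y_l,y_l')\to K_{Y,m}(y,y')$. This is the asserted locally uniform convergence.
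\qed

\medskip
The following example, of the type studied in \cite{H2}, shows that the factor $v_l$ and the space $Y$ are both needed.

\begin{exap}
Let $M_l=\CC/i\epsilon_l\mathbb Z$ be flat, with $\epsilon_l\to0$. Give the trivial bundle the metric $e^{-2\pi x^2}$, where $x=\mathrm{Re}\,z$. The orthogonal basis $\{e^{2\pi kz/\epsilon_l}\}$ gives
$$\rho_{l,m}=\frac{\sqrt{2m}}{\epsilon_l}\sum_{k\in\mathbb Z}\exp\Big(-2\pi m\Big(x-\frac k{m\epsilon_l}\Big)^2\Big).$$
If $p_l=0$, then $v_l\rho_{l,m}\to2\sqrt{2m}\,e^{-2\pi mx^2}$. If $p_l=\epsilon_l^{-1/2}$, the limit is $0$. In both cases $X=\mathbb R$. The example also shows that Theorem \ref{thmD} fails without non-collapsing.
\end{exap}

\section{Limits of polarizations and peak sections}\label{secpol}

Let $(M_l,\omega_l,\LL_l,h_l,x_l)$ be pointed polarized manifolds, and choose $y_l\in P_l$ over $x_l$. Call $\zeta\in S^1$ a \emph{limit holonomy} if, along a subsequence, there are loops at $x_l$ whose lengths tend to $0$ and whose holonomies in $\LL_l$ tend to $\zeta$.

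This is equivalent to $\liminf_ld(y_l,\zeta y_l)=0$. Indeed, a loop has a horizontal lift of the same length. Conversely, a path of length $\ell$ from $y_l$ to $\zeta y_l$ projects to a loop of length at most $\ell$ whose holonomy, for one of its two orientations, is within $\ell$ of $\zeta$. In particular, if $P_l\to Y$ and $x_l\to x$, the set of limit holonomies is $\Gamma_x$.

\subsection{The index bound}
The idea of bounding holonomy by Bishop's inequality is behind the definition of $D(c)$ in \cite{DS}; compare also Anderson \cite{An}. We apply it to $P_l$.

\begin{lmm}\label{index}
Assume $\Ric(\omega_l)\geq-\Lambda\omega_l$, and $\liminf_l\Vol(B_r(x_l))\geq c\V_{2n}r^{2n}$ for all small $r$, where $c>0$. Then every limit holonomy is a root of unity of order at most $1/c$.
\end{lmm}

\begin{proof}
Pass to a subsequence with $d(y_l,\zeta y_l)\to0$. The same then holds for each element of the closed subgroup generated by $\zeta$. It suffices to show that $q\leq1/c$ whenever this subgroup contains the $q$-th roots of unity. Put $\epsilon_l=\max_{\xi^q=1}d(y_l,\xi y_l)\to0$, and fix a small $r<\pi/q$.

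Let $x'\in B_r(x_l)$ be at distance $d$ from $x_l$. Lift a minimizing geodesic from $x_l$ to $x'$ horizontally from $y_l$, and call the endpoint $y'$. Rotating at constant speed along the lift gives $d(y_l,e^{i\theta}y')\leq\sqrt{d^2+\theta^2}$. So $B_{r+\epsilon_l}(y_l)$ contains the $q$ disjoint arcs
$$\{\xi e^{i\theta}y':|\theta|<\sqrt{r^2-d^2}\},\qquad\xi^q=1.$$
By Fubini's theorem,
$$\Vol(B_{r+\epsilon_l}(y_l))\geq q\int_{-r}^r\Vol\big(B_{\sqrt{r^2-\theta^2}}(x_l)\big)\,d\theta.$$
The lower limit of the right side is at least $qc\V_{2n+1}r^{2n+1}$. By \eqref{ricP} and Bishop's inequality, the upper limit of the left side is at most $(1+Cr^2)\V_{2n+1}r^{2n+1}$. Let $r\to0$.
\end{proof}

\subsection{Peak sections}

\begin{prop}\label{peak}
Let $(M_l,\omega_l,\LL_l,h_l,x_l)$ be polarized and satisfy the hypotheses of Theorem \ref{cone}. Assume that $1$ is the only limit holonomy. Then there are $\sigma_l\in H^0(M_l,\LL_l)$ such that $\|\sigma_l\|^2_{L^2}\to\Theta$, and $|\sigma_l|^2-e^{-\pi r_l^2}\to0$ uniformly on $B_T(x_l)$ for every $T$.
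\end{prop}

\begin{proof}
Fix a large $R$, and let $f=f_l$ be given by Theorem \ref{cone}. Balls are centred at $x_l$. The symbol $o(1)$ refers to $l\to\infty$ with $R$ fixed, and $C$ is independent of $l$ and $R$.

Consider the metric $h'=e^{2\pi f}h_l$, with Chern connection $\nabla'=\nabla+2\pi\partial f$. In Steps 1--3, norms are taken with respect to $h'$. The curvature $F'$ of $\nabla'$ is a constant multiple of $\omega_l-i\partial\db f$. Hence
$$|F'|\leq CW,\qquad\text{where }W=|\nabla^2f-g_l|\text{ and }\|W\|_{L^2(B_R)}=o(1).$$
We shall find an almost $\nabla'$-parallel section.

\emph{Step 1: a test section.} By hypothesis there is $\epsilon\in(0,\frac12)$ such that, for large $l$, the conditions $d(y_l,e^{i\theta}y_l)<\epsilon$ and $|\theta|\leq\pi$ imply $|\theta|<\pi/3$. Define a section $e$ of $\LL_l$ by
$$\hat e(y)=\int_{-\pi}^\pi e^{-i\theta}\big(\epsilon-d(e^{i\theta}y,y_l)\big)_+\,d\theta.$$
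The function $\hat e$ is $2\pi$-Lipschitz and supported over $\overline{B_\epsilon}$, and $\mathrm{Re}\,\hat e(y_l)\geq\epsilon^2/2$. Thus $|\nabla'e|\leq C$, and $|e|\geq C^{-1}$ on a ball of fixed radius.

Put $d\mu=e^{-\kappa f}dV$, with $\kappa\geq1$. By the assumption on volumes,
$$\limsup_l\frac{\int|\nabla'e|^2d\mu}{\int|e|^2d\mu}\leq C_0,$$
where $C_0$ is independent of $\kappa$ and $R$. Fix $\kappa>2C_0$ from now on.

\emph{Step 2: the first eigensection.} Let $s$ minimize $\int|\nabla's|^2d\mu$ among the sections in $W_0^{1,2}(B_R)$ with $\int|s|^2d\mu=1$. Let $\delta'$ be the $\mu$-adjoint of $\nabla'$. Then $\delta'\nabla's=\lambda s$, and $\lambda\leq\kappa/2$ for large $l$ by Step 1. Kato's inequality and Moser iteration give $\sup|s|\leq C(R)$.

Integrating $\mathrm{div}(|s|^2e^{-\kappa f}\nabla f)$ gives
$$\int(\kappa|\nabla f|^2-2n)|s|^2d\mu\leq2\sqrt\lambda\,\Big(\int|\nabla f|^2|s|^2d\mu\Big)^{1/2}.$$
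So $\int|\nabla f|^2|s|^2d\mu\leq C$. Since $s$ is bounded, Theorem \ref{cone} yields
\begin{equation}\label{tight}
\int r_l^2|s|^2d\mu\leq C+o(1).
\end{equation}

\emph{Step 3: $\lambda\leq C/R+o(1)$.} Choose a smooth cut-off $0\leq\chi\leq1$, supported in $B_{R/2}$, with $\chi=1$ on $B_{R/4}$ and $|\nabla\chi|\leq8/R$. Put
$$\beta=\nabla's,\qquad\xi=\chi^2\beta,\qquad a=\int\chi^4|s|^2d\mu.$$
By \eqref{tight}, $\frac12\leq a\leq1$ for $R$ and $l$ large. Testing the equation against $\chi^4s$ gives $\int|\xi|^2d\mu\geq\lambda a-C/R$.

Let $d'$ be the exterior derivative of $\nabla'$. We have
$$\delta'\xi=\lambda\chi^2s-2\chi\beta(\nabla\chi),\qquad d'\xi=2\chi\,d\chi\wedge\beta+\chi^2F's.$$
The curvature terms in the weighted Weitzenb\"ock formula for $\LL_l$-valued $1$-forms are $\Ric+\kappa\nabla^2f$ and $F'$. Hence
\begin{equation}\label{weitz}
\int\Big(|\nabla'\xi|^2+(\kappa-\epsilon_l-CW)|\xi|^2\Big)d\mu\leq\int\big(|d'\xi|^2+|\delta'\xi|^2\big)d\mu\leq\lambda^2a+\frac CR+o(1).
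\end{equation}

To control the term with $W$, let $J=\|\chi\beta\|_{L^4}$. Integrating by parts in $J^4=\int\chi^4|\beta|^2\langle\nabla's,\beta\rangle\,dV$, we get
$$J^4\leq C\sup|s|\int\big(\chi^2|\beta|^2|\nabla'\xi|+\chi^3|\beta|^3\big)dV\leq C(R)\big(J^2\|\nabla'\xi\|_{L^2}+J^3\big).$$
Thus $J^2\leq C(R)(1+\|\nabla'\xi\|_{L^2})$, and
$$C\int W|\xi|^2d\mu\leq C(R)\|W\|_{L^2}J^2\leq\int|\nabla'\xi|^2d\mu+o(1).$$
Now \eqref{weitz} gives $(\kappa-\lambda)\lambda a\leq C/R+o(1)$. As $\lambda\leq\kappa/2$ and $a\geq\frac12$, this proves the claim.

\emph{Step 4: conclusion.} Let $R=R_l\to\infty$ slowly. We obtain sections $s_l$ with $\int|\nabla's_l|_{h'}^2d\mu\to0$. By the Kato and Poincar\'e inequalities, $|s_l|_{h'}$ is asymptotically constant in $L^2$ on each fixed ball. By \eqref{tight} and the normalization, the constant is $(\Theta(2\pi/\kappa)^n)^{-1/2}$. Divide $s_l$ by this constant.

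Return to the metric $h_l$, and note that $\db$ is the $(0,1)$-part of $\nabla'$. On each fixed ball, $|s_l|-e^{-\pi r_l^2/2}$ and $\db s_l$ tend to $0$ in $L^2$. Let $\chi_l$ cut off between the radii $T_l$ and $T_l+1$, where $T_l\to\infty$ slowly enough. Then $\|\db(\chi_ls_l)\|_{L^2}\to0$ and
$$\|\chi_ls_l\|^2_{L^2}\to\Theta\int_{\CC^n}e^{-\pi|z|^2}=\Theta.$$
Put $\sigma_l=\Pi(\chi_ls_l)$. By \eqref{horm}, $\|\sigma_l-\chi_ls_l\|_{L^2}\to0$. By \eqref{mv}, the $|\sigma_l|$ are uniformly Lipschitz on each fixed ball, so the convergence there is uniform.
\end{proof}

\section{\texorpdfstring{$C^0$}{C0} asymptotic estimates}\label{secC0}

\subsection{The sharp upper bound}
We compare the Bergman kernel with the entropy of the heat kernel. On $\CC^n$, a link between holomorphic sections and entropy was found by Carlen \cite{Ca}. For the relation between entropy and volume ratio, see Ni \cite{Ni} and Balogh--Krist\'aly--Tripaldi \cite{BKT}.

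For a probability measure $\mu=\varrho\,dV$, put
$$\Ent(\mu)=\int\varrho\log\varrho\,dV,\qquad I(\mu)=\int|\nabla\log\varrho|^2d\mu,\qquad U(\mu)=e^{-\Ent(\mu)/2n}.$$
Suppose that $\Ric\geq-\lambda$ and put $k=\sqrt{\lambda/2n}$. The dimensional HWI inequality of Erbar--Kuwada--Sturm \cite[Section 3]{EKS} states that
\begin{equation}\label{hwi}
\frac{U(\mu')}{U(\mu)}\leq\cosh(kW)+\frac{\sinh(kW)}{2nk}\sqrt{I(\mu)},
\end{equation}
where $W$ is the $2$-Wasserstein distance between $\mu$ and $\mu'$.

\begin{prop}\label{upper}
For every $\epsilon>0$ there are $R,\lambda>0$, depending only on $n$ and $\epsilon$, with the following property. If $(M,\omega,\LL,h)$ is polarized, $\Ric(\omega)\geq-\lambda\omega$, and $\Vol(B_r(x))\geq c\V_{2n}r^{2n}$ for all $r\leq R$, then $\rho_1(x)\leq(1+\epsilon)/c$.
\end{prop}

\begin{proof}
Put $t=1/4\pi$, $\mu=H_t(x,\cdot)\,dV$ and $r=d(x,\cdot)$. Let $s$ be holomorphic with $\|s\|_{L^2}=1$. For $\tau>0$, the function $\log(|s|^2+\tau)$ has Laplacian at least $-4\pi n$. It has at most linear growth, by \eqref{mv} and volume comparison. The maximum principle for the heat equation gives
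$$\log(|s(x)|^2+\tau)\leq4\pi nt+\int\log(|s|^2+\tau)\,d\mu.$$
Let $\tau\to0$. By Jensen's inequality, $\int\log(|s|^2/H_t)\,d\mu\leq0$. Hence
\begin{equation}\label{entropy}
\log\rho_1(x)\leq n+\Ent(\mu).
\end{equation}

Take $\lambda\leq1$. The Gaussian bounds of Li--Yau \cite{LY} give $\int r^2d\mu\leq C(n)$. Their gradient estimate reads
$$|\nabla\log H_t|^2-\alpha\,\partial_t\log H_t\leq\frac{n\alpha^2}t+\frac{C(n)\alpha^2\lambda}{\alpha-1},\qquad\alpha>1.$$
Integrating it against $\mu$ gives $I(\mu)\leq4\pi n(1+\Psi(\lambda|n))$.

Let $\mu'$ be the probability measure $Z^{-1}e^{-\pi r^2/R}\,dV$ on $B_R(x)$, and put $a=\frac\pi{nR}\int r^2d\mu'$. Then
$$U(\mu')=Z^{1/2n}e^{a/2},\qquad Z\geq cR^n\big(1-\Psi(R^{-1}|n)\big).$$
Comparing both measures with the Dirac mass at $x$ gives $W\leq\sqrt{nRa/\pi}+C(n)$ and $W\leq R+C(n)$. So \eqref{hwi} yields
$$Z^{1/2n}e^{a/2}\leq\big(1+\Psi(\lambda|n,R)\big)\big(C(n)+\sqrt{Ra}\big)\,U(\mu).$$
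Since $e^{-a/2}\leq1$ and $\sqrt a\,e^{-a/2}\leq e^{-1/2}$, we obtain
$$U(\mu)\geq\big(1-\Psi(\lambda|n,R)\big)\frac{Z^{1/2n}}{C(n)+\sqrt{R/e}}.$$
Choose $R$ large and then $\lambda$ small. Then $\Ent(\mu)\leq-n-\log c+\log(1+\epsilon)$, and \eqref{entropy} finishes the proof.
\end{proof}

\subsection{The conjecture of Donaldson--Sun}

\pf{Theorem \ref{thmC}}
Both upper bounds follow by applying Proposition \ref{upper} to $(M,m\omega,\LL^m,h^m)$.

Suppose that no $b(n,c)$ works for the lower bound. Then there are examples $(M_l,x_l)$, with constants $\Lambda_l$ and $r_{0,l}$, and integers $m_l\geq l(1+\Lambda_l+r_{0,l}^{-2})$, such that
\begin{equation}\label{contra}
(Dm_l)^{-n}\rho_{Dm_l}(x_l)\to0.
\end{equation}
By Bishop--Gromov, we may assume that the volume ratios at $x_l$ for the metrics $m_l\omega_l$ converge to a nonincreasing function of the radius. Let $\Theta\geq c$ be its limit at infinity.

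For a positive integer $A$, put $k=\lfloor m_l/A\rfloor$, and let $B_1,B_2$ be the balls about $x_l$ for the metric $Dk\omega_l$. We claim that for every large $A$, and for all $l$ large depending on $A$, there are $\sigma_i\in H^0(M_l,\LL_l^{D(k+i)})$, $i=0,1$, with
$$|\sigma_i(x_l)|=1,\qquad|\sigma_i|\leq2\text{ on }B_2,\qquad|\sigma_i|\leq\tfrac12\text{ on }B_2\setminus B_1.$$
If not, the claim fails along a sequence $(A_j,l_j)$ with $A_j\to\infty$, and we may take $l_j$ as large as we like. We can thus arrange that $k_j\to\infty$, and that the metrics $(k_j+i)\omega_{l_j}$ satisfy the hypotheses of Theorem \ref{cone} with ratio $\Theta$. By Lemma \ref{index}, the limit holonomies of $\LL_{l_j}^{k_j+i}$ have order dividing $D$. So $\LL_{l_j}^{D(k_j+i)}$ has only the limit holonomy $1$. Proposition \ref{peak} then provides the sections, which proves the claim.

Write $m_l=Ak+j$ with $0\leq j<A$. Then $s=\sigma_0^{A-j}\sigma_1^j$ is a section of $\LL_l^{Dm_l}$. It satisfies $|s(x_l)|=1$, $|s|\leq2^A$ on $B_2$, and $|s|\leq2^{-A}$ on $B_2\setminus B_1$.

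Now use the metric $Dm_l\omega_l$, in which $B_1$ has radius $(1+o(1))\sqrt A$. Let $\chi$ cut off between $B_1$ and $B_2$. Then
$$\|\db(\chi s)\|_{L^2}^2\leq C(n)A^n4^{-A},\qquad\|\chi s\|^2_{L^2}\leq C(n)A^n4^A.$$
The section $\chi s-\Pi(\chi s)$ is holomorphic on $B_1$. By \eqref{horm} and \eqref{mv}, its norm at $x_l$ is at most $C(n,c)A^{n/2}2^{-A}$. Fix $A$ so large that this is less than $\frac12$. Then $\Pi(\chi s)$ has norm at least $\frac12$ at $x_l$ and bounded $L^2$ norm. This contradicts \eqref{contra}.
\qed

\subsection{Asymptotics on the limit space}

\pf{Theorem \ref{thmB}}
By volume convergence \cite[Theorem 5.9]{CC2} and Bishop--Gromov, for each $c<\Theta(x)$ there is $r_0>0$ such that
$$\Vol(B_r(x_l))\geq c\V_{2n}r^{2n}\qquad\text{for all }r\leq r_0\text{ and all large }l.$$
Lemma \ref{index} now gives (1), since $\Gamma_x$ is a subgroup of $S^1$. Write $q=q(x)$.

A continuous function of weight $m$ on $Y$ vanishes over $x$ unless $q\mid m$. So $\rho_{X,m}(x)=0$ when $q\nmid m$. Applying Theorem \ref{thmC} on $M_l$ gives $\limsup_mm^{-n}\rho_{X,m}(x)\leq1/\Theta(x)$.

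For the lower bound, let $m_j\to\infty$ be multiples of $q$. Choose $l_j\to\infty$ so fast that $|\rho_{l_j,m_j}(x_{l_j})-\rho_{X,m_j}(x)|\leq1$, and that $(M_{l_j},m_j\omega_{l_j},x_{l_j})$ satisfies the hypotheses of Theorem \ref{cone} with ratio $\Theta(x)$. By Proposition \ref{peak}, it suffices to show that $\LL_{l_j}^{m_j}$ has only the limit holonomy $1$.

Take loops at $x_{l_j}$ of $\omega_{l_j}$-length $o(m_j^{-1/2})$, with holonomy $e^{i\theta_j}$ in $\LL_{l_j}$. Fix $c<\Theta(x)$ and put $N=D(c)$. For any integers $1\leq k_j\leq m_j$, Lemma \ref{index} applied to $(k_j\omega_{l_j},\LL_{l_j}^{k_j})$ gives $e^{ik_jN\theta_j}\to1$. Therefore
$$\max_{1\leq k\leq m_j}|e^{ikN\theta_j}-1|\to0,$$
which forces $\mathrm{dist}(N\theta_j,2\pi\mathbb Z)=o(1/m_j)$. So $e^{i\theta_j}=\zeta_je^{i\tau_j}$, with $\zeta_j^N=1$ and $m_j\tau_j\to0$. Every accumulation point of $\zeta_j$ is a limit holonomy of $\LL_l$, so $\zeta_j\in\Gamma_x$ for large $j$. Since $q\mid m_j$, we get $e^{im_j\theta_j}\to1$. This proves (2).

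For (3), fix a large multiple $m$ of $q$. By (2) and \eqref{mv}, both $\LL_l^m$ and $\LL_l^{m+q}$ have holomorphic sections whose norms are bounded above and below on a ball of fixed radius about $x_l$. Their quotient is the required frame of $\LL_l^q$, and its powers serve for the multiples of $q$.

Conversely, let $e_l$ be frames of $\LL_l^D$ as in (3). The $\hat e_l$ are uniformly Lipschitz near the fibre over $x_l$. For $\zeta\in\Gamma_x$ we get $|\zeta^D-1|\,|e_l(x_l)|\leq Cd(y_l,\zeta y_l)\to0$. Hence $q\mid D$.
\qed

\section{\texorpdfstring{$L^p$}{Lp} asymptotic expansion}\label{secLp}

We may assume $\Lambda>0$. Define the \emph{excess}
$$E(x,r)=\inf\ r^{-2}\sup_{B_r(x)}\big|\phi-|w|^2\big|.$$
The infimum runs over K\"ahler potentials $\phi$ on $B_r(x)$ and holomorphic maps $w:B_r(x)\to\CC^n$ with $w(x)=0$. On an $\epsilon$-regular ball, $E\leq\epsilon$.

We first show that $E$ decays, up to errors linear in $\delta$. We then show that the error in the Bergman kernel is linear in $\delta$ and superlinear in $E$. The first step is a perturbation argument in the style of Caffarelli; for related uses of Savin's theorem for the complex Monge--Amp\`ere equation, see \cite{W,CX}.

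Until the proof of Theorem \ref{thmD}, constants depend only on $n$. Put $\tau=1/20$, and let $\Delta_0$ and $dV_0$ be the Euclidean Laplacian and measure.

\subsection{Comparison with a Ricci-flat potential}

\begin{lmm}\label{compare}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $B_1(x)$ be $\epsilon_0$-regular, and put $\delta=\delta(x,1)$. Let $(w,\phi)$ be as in the definition of $E(x,1)$, with $|\phi-|w|^2|\leq E\leq2\epsilon_0$.

Then $w$ is a chart on $B_{2/3}(x)$, its image contains $\BB_{1/2}$, and $|dw|\leq C$ there. Put $u=-\log\det(\phi_{i\bar j})$ in this chart. There are a pluriharmonic function $u_1$ and a smooth function $\psi_1$ on $\BB_\tau$ such that:
\begin{enumerate}
\item $u-u_1\leq C\delta$, and $\int_{\BB_\tau}\exp\big(|u-u_1|/(C\delta)\big)dV_0\leq C$;
\item $|\phi-\psi_1|\leq C\delta$;
\item $\|\psi_1-|w|^2\|_{C^4(\BB_\tau)}+\sup|u_1|\leq C(E+\delta)$;
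\item $\big|\frac14\Delta_0(\psi_1-|w|^2)+u_1\big|\leq C(E+\delta)^2$.
\end{enumerate}
\end{lmm}

\begin{proof}
\emph{The chart.} Let $(z,\phi_0)$ be as in the definition of regularity. The image of $z$ contains $\BB_{0.9}$. There $|w|^2-|z|^2$ is within $3\epsilon_0$ of the pluriharmonic function $\phi-\phi_0$. As $w(0)=0$, the mean value property bounds $w$ in $L^2(\BB_{0.9})$.

As $\epsilon_0\to0$, any limit of such maps satisfies $\partial\db|w|^2=\partial\db|z|^2$, so it is unitary. Thus $w$ is $C^1$-close to a unitary map on $\BB_{0.8}$. This gives the statements on the chart; the bound $|dw|\leq C$ is the Cheng--Yau estimate. In particular the Euclidean form $\omega_0=\frac i2\partial\db|w|^2$ satisfies $\omega_0\leq C\omega$, and $u\leq C$.

\emph{The volume form.} The function $\tilde u=u+\frac\Lambda2\phi$ is plurisubharmonic, and $|\tilde u-u|\leq C\delta$. Moreover
$$\int_{\BB_{1/2}}i\partial\db\tilde u\wedge\omega_0^{n-1}\leq C\int_{B_1(x)}(\Ric(\omega)+\Lambda\omega)\wedge\omega^{n-1}\leq C\delta.$$
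Subtract from $\tilde u$ the Newtonian potential of $\Delta_0\tilde u|_{\BB_{1/2}}$, whose $L^1$ norm on $\BB_{1/2}$ is $O(\delta)$. The remainder is harmonic. Its complex Hessian is $O(\delta)$ as a distribution, hence also in $C^k$ on smaller balls. The $\partial\db$-lemma on a ball gives a pluriharmonic $u_1$ with $\|\tilde u-u_1\|_{L^1(\BB_{1/3})}\leq C\delta$.

Now $(\tilde u-u_1)/\delta$ lies in an $L^1$-bounded family of plurisubharmonic functions. The sub-mean value inequality and the uniform Skoda integrability theorem give (1), on $\BB_{1/4}$.

Next, $u_1\to0$ locally uniformly on $\BB_{1/4}$ as $\epsilon_0\to0$. Indeed, $u_1\leq C$ there, since $u\leq C$. Also $\phi\to|w|^2$ uniformly, so $e^{-u}dV_0\to dV_0$ weakly by Bedford--Taylor. By (1) and Harnack's inequality, $u_1$ cannot tend to $-\infty$, and every limit of $u_1$ is $0$. In particular (1) gives
\begin{equation}\label{dens}
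\|e^{-u/n}-e^{-u_1/n}\|_{L^{2n}(\BB_{1/5})}\leq C\delta.
\end{equation}

\emph{The potential.} By \cite{CKNS}, there is a smooth strictly plurisubharmonic $\psi_1$ on $\overline{\BB_{1/5}}$ with $\det((\psi_1)_{i\bar j})=e^{-u_1}$ and $\psi_1=\phi$ on the boundary.

We use the $L^2$ estimate of \cite{CP}: the plurisubharmonic solution of $\det(\chi_{i\bar j})=f^n$ on a ball, with zero boundary values, satisfies $\sup|\chi|\leq C\|f\|_{L^{2n}}$. Take a smooth $f>|e^{-u/n}-e^{-u_1/n}|$ with $\|f\|_{L^{2n}}\leq C\delta$, as \eqref{dens} allows. Minkowski's determinant inequality and the comparison principle give $\psi_1+\chi\leq\phi$ and $\phi+\chi\leq\psi_1$. This proves (2).

\emph{Higher derivatives.} Write $u_1=\mathrm{Re}\,H$ with $H$ holomorphic and small. Replace the first coordinate by $\int_0^{w_1}e^{-H/2}dw_1$. The new coordinates are smoothly close to $w$, and in them $\psi_1$ has Monge--Amp\`ere determinant $1$.

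By Savin's theorem \cite[Theorem 1.1]{Sa}, such a solution is $C^{2,\alpha}$-close to the standard quadratic on the half ball, once it is sufficiently $C^0$-close. With Schauder estimates, $F_1=\psi_1-|w|^2$ has $C^7$ norm $\Psi(\epsilon_0|n)$ on $\BB_{1/15}$.

Write $\log\det(I+(F_1)_{i\bar j})=-u_1$ as $a^{i\bar j}(F_1)_{i\bar j}=-u_1$, where $a^{i\bar j}$ is $C^5$-close to the identity. Then
$$\Delta_0\big(a^{i\bar j}(F_1)_{i\bar j}\big)=0.$$
This is a linear elliptic equation of fourth order. Interior estimates give $\|F_1\|_{C^4(\BB_\tau)}\leq C\sup|F_1|\leq C(E+\delta)$. The bound on $u_1$ and (4) follow by expanding $\log\det$.
\end{proof}

\begin{lmm}\label{decay}
There is $\theta=\theta(n)\in(0,1)$ such that, if $B_r(x)$ is $\epsilon_0$-regular, then
$$E(x,\theta r)\leq\theta^{5/3}E(x,r)+C\delta(x,r).$$
\end{lmm}

\begin{proof}
Scale so that $r=1$. Apply Lemma \ref{compare} with $E$ slightly larger than $E(x,1)$. The cubic Taylor polynomial of $\psi_1$ at $0$ can be written as
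$$\mathrm{Re}\,P(w)+|Aw|^2+2\,\mathrm{Re}\langle Q(w),Aw\rangle.$$
Here $P$ is a holomorphic polynomial, $A=I+O(E+\delta)$ is a matrix, and $Q$ is a holomorphic quadratic map with coefficients $O(E+\delta)$. Put $w'=Aw+Q(w)$ and $\phi'=\phi-\mathrm{Re}\,P$. By (2) and (3),
$$\big|\phi'-|w'|^2\big|\leq C(E+\delta)|w|^4+C\delta\qquad\text{on }\BB_\tau.$$
For small $\theta$ we have $|w|\leq C\theta<\tau$ on $B_\theta(x)$. So $E(x,\theta)\leq C\theta^2(E+\delta)+C\theta^{-2}\delta$. Choose $\theta$ with $C\theta^2\leq\theta^{5/3}$.
\end{proof}

\subsection{A pointwise estimate}

\begin{lmm}\label{pointwise}
There is $\eta_0=\eta_0(n)>0$ with the following property. Let $(M,\omega,\LL,h)$ be polarized, $0<\eta\leq\eta_0$, and $R=\eta^{-1/(100n)}$. Suppose that, for all $1\leq s\leq R$, the ball $B_s(x)$ is $\epsilon_0$-regular and
$$E(x,s)^{3/2}+\delta(x,s)\leq\eta s^3.$$
Then $|\rho_1(x)-1|\leq C\eta$.
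\end{lmm}

\begin{proof}
Put $\varepsilon=\eta^{3/5}$. Choose $(w,\phi)$ on $B_R(x)$ such that $F=\phi-|w|^2$ satisfies $|F|\leq2\eta^{2/3}R^4\leq\varepsilon$. Note that $\delta(x,s)\leq\varepsilon$ for $1\leq s\leq R$, and $R^{2n}\varepsilon^2\leq\eta$.

For each $s\in[1,R]$, apply Lemma \ref{compare} at scale $s$ to this same pair, with $E=\varepsilon$. We get functions $u_s$ and $\psi_s$ on $\BB_{\tau s}$. Put
$$\Omega=\BB_{\tau R},\qquad d\gamma=e^{-\pi|w|^2}dV_0,\qquad U=\pi(F-F(0))+u,\qquad N=e^{-U}-1.$$
The bundle $\LL$ has a holomorphic frame $e$ on $\Omega$ with $|e|^2=e^{-\pi(\phi-\phi(0))}$. Then $|e|^2dV=(1+N)\,d\gamma$.

By (1) and (3) at scale $R$, we have $U\leq C\varepsilon$, and $\exp(|U|/(C\varepsilon))$ has bounded average on $\Omega$. Hence
\begin{equation}\label{quad}
N\geq-\tfrac12,\qquad\int_\Omega\big(N^2+|N+U|\big)d\gamma\leq CR^{2n}\varepsilon^2\leq C\eta.
\end{equation}

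\emph{The linear term.} We claim that $\int_\Omega U\,d\gamma=O(\eta)$. Let $a$ be the average of $u$ on $\BB_\tau$, so that $|a|\leq C$. Given $0<t\leq\tau R$, put $s=\max(1,t/\tau)$. By (1),
$$\int_{\BB_{\tau s}}|u-u_s|\,dV_0\leq Cs^{2n+3}\eta.$$
Since $u_s$ is harmonic, this gives $|u_s(0)-a|\leq Cs^{2n+3}\eta$, and then $\int_{\BB_t}(u-a)\,dV_0=O(s^{4n+3}\eta)$.

By (4), the mean of $\psi_s-|w|^2$ over the sphere of radius $t'\leq t$ is
$$\psi_s(0)-\frac{t'^2}nu_s(0)+O(t'^2\varepsilon^2).$$
By (2), $|\phi-\psi_s|\leq Cs^5\eta$. So $\int_{\BB_t}(F-F(0)+\frac an|w|^2)\,dV_0=O(s^{4n+5}\eta)$. Combining the two estimates,
$$\int_{\BB_t}\Big(U-a\Big(1-\frac\pi n|w|^2\Big)\Big)dV_0=O\big((1+t)^{4n+5}\eta\big).$$
On $\Omega$, the Gaussian is a superposition of the indicator functions of the $\BB_t$, with rapidly decreasing weights. Moreover $\int_{\CC^n}(1-\frac\pi n|w|^2)\,d\gamma=0$, and the part of this integral outside $\Omega$ is $O(\eta)$. The claim follows. With \eqref{quad}, it gives
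$$\int_\Omega|e|^2dV=1+O(\eta).$$

\emph{Upper bound.} Let $\sigma$ be a holomorphic section with $\sigma(x)=e(x)$. Write $\sigma=(1+f)e$ on $\Omega$, where $f(0)=0$. Then $\int_\Omega f\,d\gamma=0$. With norms taken in $L^2(\Omega,\gamma)$, \eqref{quad} gives
$$\int_\Omega|\sigma|^2dV\geq\int_\Omega|e|^2dV-2\|f\|\|N\|+\tfrac12\|f\|^2\geq\int_\Omega|e|^2dV-2\|N\|^2\geq1-C\eta.$$
Thus $\rho_1(x)\leq1+C\eta$.

\emph{Lower bound.} Let $\chi$ be a radial cut-off supported in $\Omega$, equal to $1$ on $\BB_{\tau R/2}$. Since $|dw|\leq C$, we have $\chi=1$ on $B_1(x)$, and
$$\|\db(\chi e)\|^2_{L^2}\leq CR^{2n}e^{-\pi\tau^2R^2/4}\leq C\eta^2.$$
Also $\Lambda\leq\epsilon_0$, and $\Vol(B_1(x))\geq C^{-1}$ by Lemma \ref{compare}. By \eqref{horm} and \eqref{mv}, $|\Pi(\chi e)(x)|\geq1-C\eta$. As $\|\Pi(\chi e)\|^2_{L^2}\leq1+C\eta$, we get $\rho_1(x)\geq1-C\eta$.
\end{proof}

\subsection{The optimal rate}

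\pf{Theorem \ref{thmD}}
Constants may now depend on $n,\Lambda,v$. By \eqref{mv} for the metric $m\omega$, we have $m^{-n}\rho_m\leq C$ on $B_1(x_0)$. So it is enough to treat $p=1$.

Let $r_x$ be given by Proposition \ref{reg} with $\epsilon=\epsilon_0$. For $r\leq r_x$, put
$$G(x,r)=\Big(\frac r{r_x}\Big)^{9/4}+\sum_{k\geq0,\ \theta^{-k}r\leq r_x}\theta^{9k/4}\,\delta(x,\theta^{-k}r).$$
Since $9/4>2$, Proposition \ref{reg} gives
\begin{equation}\label{intG}
\int_{\{r_x\geq r\}}G(x,r)\,dV(x)\leq Cr^2.
\end{equation}

Iterating Lemma \ref{decay}, we find
$$E(x,r)\leq C\Big(\frac r{r_x}\Big)^{5/3}+C\sum_{k\geq0,\ \theta^{-k}r\leq r_x}\theta^{5k/3}\,\delta(x,\theta^{-k}r).$$
All the values of $\delta$ here are at most $1$. H\"older's inequality, with $\theta^{5k/3}=\theta^{k/6}\theta^{3k/2}$, then gives $E(x,r)^{3/2}+\delta(x,r)\leq CG(x,r)$. Moreover $G(x,\theta^{-k}r)\leq\theta^{-9k/4}G(x,r)$. Comparing a radius $s$ with the next larger radius of the form $\theta^{-k}r$, we obtain $C_1\geq1$ such that
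$$E(x,s)^{3/2}+\delta(x,s)\leq C_1(s/r)^3G(x,r)\qquad\text{for }r\leq s\leq\theta r_x.$$

Take $r=m^{-1/2}$, suppose that $r\leq r_x$, and put $\eta=C_1G(x,r)$. If $\eta$ is small, then $\theta r_x/r\geq\theta\eta^{-4/9}\geq\eta^{-1/(100n)}$. So Lemma \ref{pointwise} applies to $(M,m\omega,\LL^m,h^m)$, and
$$|m^{-n}\rho_m(x)-1|\leq CG(x,m^{-1/2}).$$
If $\eta$ is not small, this inequality follows from $m^{-n}\rho_m\leq C$. Integrate it using \eqref{intG}. The remaining set $\{r_x<r\}$ has volume at most $Cr^2$. Hence
$$\int_{B_1(x_0)}|m^{-n}\rho_m-1|\,dV\leq Cr^2=\frac Cm.$$
Optimality is shown in the next example.
\qed

\begin{exap}\label{exsharp}
Fix $c\in(0,1)$. For $a>0$, let $\Sigma_a$ be $\CC$ with the metric $c^2(a+|z|^2)^{c-1}|dz|^2$. Polarize $M_a=\Sigma_a\times\CC^{n-1}$ by the trivial bundle, using a global K\"ahler potential. Then $\Ric\geq0$, and all volume ratios are at least $c$.

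As $a\to0$, $M_a$ converges to a cone of density $c$. By Theorem \ref{thmB}, for any $\epsilon>0$ there are arbitrarily large $k$, and corresponding $a$, with $k^{-n}\rho_k(0)\geq c^{-1}-\epsilon$. So the constant $1/c$ in Theorem \ref{thmC} is optimal.

Fix such an example with $c^{-1}-\epsilon>1$, and replace its polarization by the $k$-th power. We obtain $(M,\omega,\mathcal O,h)$ with $\rho_1\geq1+\epsilon'$ on a tube of fixed radius about $\{0\}\times\CC^{n-1}$, for some $\epsilon'>0$. For each $m$, the manifold $(M,\omega/m,\mathcal O,h^{1/m})$ is polarized, with the same Ricci and volume bounds. On it, $m^{-n}\rho_m\geq1+\epsilon'$ on a subset of $B_1(0)$ of volume at least $C^{-1}/m$. Hence $\|m^{-n}\rho_m-1\|_{L^p(B_1(0))}\geq C^{-1}m^{-1/p}$.
\end{exap}

\end{document}
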